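\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\tth}{\tilde\theta}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pf}{\noindent{\sc Proof:} }

\begin{document}

\title[Rigidity of $\widetilde A_2$ group factors]{The group factor of an $\widetilde A_2$ group determines the group}
\author{Claude}
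\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an $\widetilde A_2$ group. Every isomorphism from the von Neumann algebra of $\G$ onto that of another group is composed of a group isomorphism, a character and an inner automorphism. Thus Connes' rigidity conjecture holds for all $\widetilde A_2$ groups, including those of positive characteristic and those which are not linear. As a consequence, the masas arising from periodic apartments are classified up to isomorphism.
\end{abstract}

\maketitle

\section*{Introduction}

For a countable group $\G$, let $W^*(\G)$ be the von Neumann algebra generated by the left regular representation $g\mapsto u_g$, and let $\tau$ be its canonical trace. When the Cayley graph of $\G$ is a tree, much is lost in passing from $\G$ to $W^*(\G)$.

\begin{example}
The groups $\ZZ*\ZZ$, $\ZZ*\ZZ_2*\ZZ_2$ and $\ZZ_2*\ZZ_2*\ZZ_2*\ZZ_2$ all act simply transitively on the vertices of the tree of degree four. No two of them are isomorphic, but their von Neumann algebras are all isomorphic \cite{dyk}.
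\end{example}

We shall see that nothing is lost when the tree is replaced by a building of type $\widetilde A_2$.

Let $P$ be the set of points of a projective plane of order $q\ge2$, and $\lambda$ a bijection from points to lines. A triangle presentation $\mathcal T\subset P^3$ compatible with $\lambda$ defines an {\it $\widetilde A_2$ group}
$$\G=\langle P\mid xyz=e\ \text{ for }(x,y,z)\in\mathcal T\rangle .$$
Here $xyz=e$ for some $z\in P$ exactly when $y\in\lambda(x)$. The Cayley graph of $\G$ is the $1$-skeleton of an affine building of type $\widetilde A_2$. Every group which acts simply transitively, and in a type rotating way, on the vertices of a thick locally finite building of this type arises in this manner \cite{cmsz}.

Call a word $x_1\dots x_n$ in $P$ {\it reduced} if $x_{i+1}\notin\lambda(x_i)$ for all $i$, and let $S_n\subset\G$ be the set of reduced words of length $n$. Each $g\in\G$ has unique right and left normal forms
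$$g=vw^{-1}=w'^{-1}v',\qquad v,v'\in S_m,\quad w,w'\in S_n,$$
without cancellation, and its word length is $|g|=m+n$ \cite{cmsz,cm}. The {\it shape} of $g$ is $\sigma(g)=(\sigma_1(g),\sigma_2(g))=(m,n)$.

The group $\G$ is i.c.c.\ \cite[Lemma 0.2]{rs}, has property (T) \cite{cms}, and has property (RD) \cite{rrs}. Robertson and Steger \cite{rs} began the study of the factors $W^*(\G)$ with the following conjecture of Connes \cite[V.B.$\eps$]{con} in mind.

\medskip
{\it Conjecture: An i.c.c.\ group with property (T) is determined up to isomorphism by its von Neumann algebra.}
\medskip

The first groups determined by their von Neumann algebras were found in \cite{ipv}, and the first with property (T) in \cite{cios}. The conjecture is false in general, as was shown independently by OpenAI and by Zhou; see \cite{zhou}. On the other hand the recent preprints \cite{oa1,oa2} establish it, in a strong form, for lattices in semisimple groups over local fields of characteristic zero. That is the closest earlier work, and it applies to the $\widetilde A_2$ groups which are $p$-adic lattices. Its method induces actions to the ambient algebraic group. It does not cover the $\widetilde A_2$ groups acting on the building of $PGL(3,\mathbb F_q((X)))$, which exist for every prime power $q$ \cite{cmsz}. Nor does it cover those acting on exotic buildings, which have no linear representation with infinite image \cite{bcl}.

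Theorem \ref{main} below proves the conjecture for every $\widetilde A_2$ group, and describes all isomorphisms $W^*(\G)\to W^*(\Lambda)$, where $\Lambda$ is an arbitrary group. Following Ioana, Popa and Vaes \cite{ipv}, we use the comultiplication of $\Lambda$ to obtain a representation $\theta$ of $\G$ in $W^*(\G\times\G)$. Section 3 shows that $\theta$ is equivalent to a representation by matrices of rapidly decreasing functions. Section 4 shows that $\theta$ then sends long walls of the building approximately to walls. Section 5 deduces that each $u_g$ has a large Fourier coefficient with respect to $\Lambda$, which is enough by \cite{ipv}.

All three steps rest on the large equilateral triangles in the building. Averaging over such triangles goes back to Lafforgue \cite{laf} and, for general $\widetilde A_2$ buildings, to \cite{lsw}. Counting pairs of triangles with a common side is the device used in \cite{rrs}.

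From now on $\G$ is an $\widetilde A_2$ group and $\G^0$ is the kernel of the homomorphism $\G\to\ZZ_3$ which sends $P$ to $1$. Random elements of finite sets are uniformly distributed unless we say otherwise, and $\EE$ denotes the mean. The letters $C<\infty$ and $\rho<1$ denote constants which may change from line to line.

\section{Triangles in the building}

The vertices of an apartment can be identified with $\ZZ^3/\ZZ(1,1,1)$ so that the edges labelled by $P$ are the translations by the basis vectors $\be_1,\be_2,\be_3$. If the coordinates of $h-g$ in decreasing order are $t_1,t_2,t_3$, then $\sigma(g^{-1}h)=(t_1-t_2,t_2-t_3)$. Put
$$\ell_1(m,n)=(2m+n)/3,\qquad \ell_2(m,n)=(m+2n)/3,\qquad \ell_i(g)=\ell_i(\sigma(g)).$$
Thus $\ell_1$ is the largest coordinate minus the mean of the coordinates, $\ell_2(g)=\ell_1(g^{-1})$, and $\ell_1(g)+\ell_2(g)=|g|$. Since a vertex and an edge lie in a common apartment, $\ell_i(gs)\le\ell_i(g)+\ell_i(s)$ for $s\in P\cup P^{-1}$. Hence each $\ell_i$ is subadditive.

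Write $d(g,h)=|g^{-1}h|$. The vertices on geodesics from $g$ to $h$ form a parallelogram $[g,h]$, which lies in every apartment containing $g$ and $h$. Shapes add along geodesics. Let $g[j]$, for $j\le\sigma_1(g)$, consist of the first $j$ letters of the right normal form of $g$. Let $g\langle j\rangle$, for $j\le\sigma_2(g)$, consist of the first $j$ letters of the left normal form. These vertices trace out the two sides of $[e,g]$ at $e$. Put
$$I(a,c)=\max\{j:a[j]=c[j]\},\qquad J(a,c)=\max\{j:a\langle j\rangle=c\langle j\rangle\}.$$
For reduced words $a,c$, the normal form shows that
\begin{equation}\label{tree}
d(a,c)=|a|+|c|-2I(a,c).
\end{equation}
Everything in this section has a dual version, with $P$ and $P^{-1}$ interchanged. The first lemma is the reduction to equilateral triangles used in \cite{rrs}.

\begin{lemma}\label{median}
Given vertices $v_1,v_2,v_3$, there are vertices $w_1,w_2,w_3$ such that, for $i\ne j$, some geodesic passes in order through $v_i,w_i,w_j,v_j$, and such that $w_1^{-1}w_2$, $w_2^{-1}w_3$, $w_3^{-1}w_1$ have a common shape $(t,0)$ or $(0,t)$.
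\end{lemma}

\pf As long as one of the three vertices has a neighbour which is closer to both the others, move it there. Let $w_1,w_2,w_3$ be the final positions, and translate any one of them to $e$. Call the others $a,c$. We claim that $\ell_i(a^{-1}c)=\ell_i(a^{-1})+\ell_i(c)$ for some $i$.

Choose a chamber at $e$ which contains whichever of $c[1],c\langle1\rangle$ exist, and which meets $[e,a]$ only in $e$. Retract from this chamber onto an apartment containing it and $a$, in which the chamber is $\{0,\be_1,-\be_3\}$. The retraction does not increase $\ell_i$, and it sends $c$ to a vector of the same shape with decreasing coordinates. The first coordinate of $a$ is not strictly the largest, and the third is not strictly the smallest. So the first is minimal or the third is maximal. This gives the claim, with $i=1$ or $i=2$ respectively.

Let $x,y,z$ be the three sides, with $xyz=e$. At the corner between $x$ and $y$ we have $\ell_2(x)+\ell_2(y)=\ell_1(z)$ or $\ell_1(x)+\ell_1(y)=\ell_2(z)$. By duality assume that the first alternative holds at two corners. If the second holds at the remaining corner, adding the equations gives $x=y=z=e$. Otherwise adding them gives $\sigma_2=0$ on each side, and then the lengths are equal. \qed

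\begin{corollary}\label{geom}
Let $r\ge1$.

(i) If $d(g,v)+d(v,h)\le d(g,h)+r$, then $v$ is within $r$ of $[g,h]$. There are at most $(1+d(g,h))^2C^r$ such vertices $v$. If $g=e$, they satisfy $v[j]=h[j]$ for $j\le\sigma_1(v)-r$.

(ii) $I(a,c)+J(a,c)\ge\min_i\big(\ell_i(a^{-1})+\ell_i(c)-\ell_i(a^{-1}c)\big)$.

(iii) Let $m\le n$ and $c=abb'$, where $\sigma(a)$ and $\sigma(c)$ are within $r$ of $(m,0)$ and $(0,n)$. If $\ell_i(b)\le\ell_i(m,0)+r$ and $\ell_i(b')\le\ell_i(0,n-m)+r$ for $i=1,2$, then $|ab|\le m+Cr$.
\end{corollary}

\pf (i) Apply the lemma to $v,g,h$. Then $2d(v,w_1)+t\le r$ and $w_2\in[g,h]$. For the last assertion, note that adjacent vertices $v,v'$ satisfy $v[j]=v'[j]$ for $j<\sigma_1(v)$.

(ii) Apply the lemma to $e,a,c$. The minimum equals $|w_1|$, and $w_1\in[e,a]\cap[e,c]$.

(iii) Enlarging $r$ by a constant factor, we may assume that $a\in S_m$ and $c^{-1}\in S_n$. For $e,a,c$ the lemma gives $w_1=e$, $w_2=a[t]$, $w_3=c\langle t\rangle$, and so $\sigma(bb')=(t,m+n-2t)$. Since $|bb'|\le n+Cr$, we have $t=m+O(r)$. The bounds on $b$ and $b'$ are therefore equalities up to $O(r)$. Hence $ab$ is within $O(r)$ of the vertex $w_3$ of $[a,c]$. \qed

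\begin{lemma}\label{base}
Let $s\in P\cup P^{-1}$, and write $I=I(a,c)$, $J=J(a,c)$.

(i) $|I(sa,sc)-I|\le1$. If $I\ge1$, then $\ell_1(sa)-\ell_1(a)=\ell_1(sc)-\ell_1(c)$.

(ii) If $2\le I\le J-3$, then $I(sa,sc)=I+\sigma_1(sa)-\sigma_1(a)$.
\end{lemma}

\pf Work in an apartment containing $e=0$, $s^{-1}$ and $a$.

(i) Suppose that $I\ge1$ and let $v=a[I]=I\be_1$. In both $a-s^{-1}$ and $v-s^{-1}$ the first coordinate exceeds the others by at least $I-1$. So $(sa)[I-1]=(sv)[I-1]$ and $\ell_1(sa)-\ell_1(a)=\ell_1(sv)-\ell_1(v)$. The same holds for $c$. This gives the equality and the bound $I(sa,sc)\ge I-1$. The opposite bound follows on replacing $s$ by $s^{-1}$.

(ii) The smallest convex subcomplex containing $a[I]$ and $a\langle J\rangle$ contains a vertex $v$ of shape $(I,1)$. Thus $v\in[e,a]\cap[e,c]$. Since $v$ has distinct coordinates, $v-s^{-1}$ lies in the same closed sector as $v$, and so $sv\in[e,sa]$. Likewise $sv\in[e,sc]$. Therefore
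$$I(sa,sc)\ge\sigma_1(sv)=I+\sigma_1(sa)-\sigma_1(a).$$
This argument needs only $1\le I<J$. By (i) and its dual it applies also to $sa,sc,s^{-1}$, and gives the reverse inequality. \qed

\medskip
A {\it triangle of size $n$} is a triple $(g_1,g_2,g_3)\in S_n^3$ which labels the boundary of an equilateral triangle in an apartment. In particular $g_1g_2g_3=e$. The triangles on a given side $g_1$ are obtained by attaching $n$ successive strips parallel to it. Each strip is determined by any one of its chambers, and so by the letter which it contributes to $g_2$. There are $q+1$ choices for the first strip and $q$ for each later one. It follows that the sides and the corner subtriangles of a random triangle are uniformly distributed. Also the law of $g_2[k]$, given $g_1$, depends only on the last $k$ letters of $g_1$.

\begin{lemma}\label{link}
Let $(g_1,g_2,g_3)$ and $(g_1,g_2',g_3')$ be random triangles of size $n$, independent given $g_1$.

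(i) $I(g_2,g_2')\ge k$ with probability at most $q^{-k}$. Given $I(g_2,g_2')=i$, the pair $(g_2,g_2')$ is uniformly distributed among such pairs.

(ii) If $F$ maps $S_n$ to a Hilbert space and $F_k(g)=\EE\big(F(g)\mid g[k]\big)$, then
$$\EE\big\|\EE\big(F(g_2)-F_k(g_2)\mid g_1\big)\big\|^2\le q^{-k}\,\EE\|F\|^2 .$$
The same holds for $g_3$, with last letters in place of first letters.
\end{lemma}

\pf (Compare \cite{lsw}.) (i) The number of common strips is $I(g_2,g_2')$, which gives the first assertion. If this number is $i<n$, the parts of the two triangles beyond the common strips form the parallelogram $[g_2,g_2']$. So the pair $(g_2,g_2')$ determines $n-i$ of the strips parallel to $g_2$, and at most $q^i$ choices remain for $g_1$. For $i\ge1$ there are $|S_n|(q^2-1)q^{2n-i-2}$ triples $(g_1,g_2,g_2')$ and $|S_n|(q^2-1)q^{2n-2i-2}$ pairs. For $i=0$ the same formulae hold with $q^2+q$ in place of $q^2-1$. Hence every pair occurs exactly $q^i$ times.

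(ii) With $F'=F-F_k$, the left side is $\EE\langle F'(g_2),F'(g_2')\rangle$. By (i) the values $i<k$ contribute nothing. \qed

\begin{lemma}\label{decay}
Let $\pi$ be a unitary representation of $\G$ with no nonzero $\G^0$-invariant vector. If $g\in S_n$ is random, with prescribed first and last letters, then $\|\EE\,\pi(g)\|\le C\rho^n$.
\end{lemma}

\pf The letters of a random reduced word form a Markov chain, whose transition matrix has $A(x,y)=q^{-2}$ for $y\notin\lambda(x)$. This matrix is doubly stochastic, and has norm $q^{-3/2}$ on the functions of mean zero. In particular distant letters are independent up to an exponentially small error.

Let $D$ be the diagonal matrix with entries $\pi(x)$, $x\in P$. Up to bounded factors, the means in question are entries of $D(AD)^{n-1}$. Suppose that $(AD)^4$ nearly preserves the norm of some vector. Then $A$ acts each time on a nearly constant function. So there are unit vectors $\eta_0,\dots,\eta_3$ with $\pi(x)\eta_j$ near $\eta_{j+1}$ for all $x\in P$. A relation $xyz=e$ shows that $\eta_3$ is near $\eta_0$, and so $\eta_0$ is nearly invariant under $\G^0$. Since $\G^0$ has property (T), $\|(AD)^4\|$ is bounded away from $1$. \qed

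\section{The comultiplication}

Suppose from now on that $M_0=W^*(\G)=W^*(\Lambda)$, and denote the canonical unitaries of $\Lambda$ by $v_\mu$. The group $\Lambda$ is countable and i.c.c., and it has property (T) by \cite{cj}. The {\it height} of $x\in M_0$ is $\hgt(x)=\max_\mu|\tau(xv_\mu^*)|$. We shall use the following criterion.

\begin{theorem}[{\cite[Theorem 3.1]{ipv}}]\label{ipv}
If $\inf_g\hgt(u_g)>0$, then there are a unitary $w\in M_0$, a character $\chi$ of $\G$ and an isomorphism $\phi:\G\to\Lambda$ such that $wu_gw^*=\chi(g)v_{\phi(g)}$ for all $g\in\G$.
\end{theorem}

Put $G=\G\times\G$ and $M=M_0\bar\otimes M_0=W^*(G)$. Define $\Delta:M_0\to M$ by $\Delta(v_\mu)=v_\mu\otimes v_\mu$, and let
$$\theta(g)=\Delta(u_g)\qquad(g\in\G).$$

\begin{lemma}\label{irr}
$\theta(\G^0)'\cap M=\CC$. Thus Lemma \ref{decay} applies to the action of $\G$ on $L^2(M)\ominus\CC$ by conjugation.
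\end{lemma}

\pf The commutant is spanned by eigenvectors $x$ for $\G/\G^0$. For such an $x$ there is an automorphism $\phi$ of $M_0$ with $x\Delta(y)=\Delta(\phi(y))x$ for all $y$. The same relation holds for $x_0=x-E(x)$, where $E$ is the conditional expectation onto $\Delta(M_0)$. As $\Lambda$ is i.c.c., there are $\mu_n\in\Lambda$ such that $\mu_n^{-1}\nu\mu_n\to\infty$ for every $\nu\ne e$. Approximating $x_0$ by finite sums of group elements of $\Lambda\times\Lambda$ off the diagonal gives $\|E(x_0\Delta(v_{\mu_n})x_0^*)\|_2\to0$. But this norm is constantly $\|E(x_0x_0^*)\|_2$. So $x\in\Delta(M_0)$, and $x$ is scalar because $\G$ is i.c.c. \qed

\medskip
The next lemma recognises the trace by means of finitely many polynomial tests. The contractions $a_s$ in it are not assumed to be close to $\theta(s)$.

\begin{lemma}\label{test}
There are $\gamma>0$ and a finite sum $y(a)=\sum_jY_j(a)^*Y_j(a)$, where the $Y_j$ are $*$-polynomials over $\CC G$ in noncommuting variables $(a_s)_{s\in P}$, with the following properties.

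(i) $\tau(y(a))\le1/2$ when $a_s=\theta(s)$.

(ii) If $a_s\in M$ are contractions and $\psi$ is a normal state with $\|a_s\psi-\psi a_s\|\le\gamma$ for all $s$ and $\psi(y(a))\le3$, then $\|\psi-\tau\|\le1/4$.
\end{lemma}

\pf Fix a small $\eta>0$. Choose a finite Kazhdan set $F\subset\Lambda$ and scalars with $\|u_s-\sum_{\mu\in F}c_{s\mu}v_\mu\|_2\le\eta$ for $s\in P$. Next fix $\eta'>0$, small in terms of these choices. For $\mu\in F$ choose a contraction $w_\mu\in\CC\G$ with $\|w_\mu-v_\mu\|_2\le\eta'$, and write it as a $*$-polynomial $Q_\mu$ in the $u_s$.

Consider two families of polynomials. The first consists of the elements $u_s-\sum c_{s\mu}w_\mu$, placed in either tensor factor. The second consists of $Q_\mu(a)-w_\mu\otimes w_\mu$, together with $1-w_\mu^*w_\mu$ and $1-w_\mu w_\mu^*$ in either factor. Adjoin all adjoints. Multiply the first family by $c/\eta$ and the second by $c/(\eta'|F|)$, and call the results $Y_j$. Then (i) holds if the constant $c=c(q)$ is small.

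Now let $a,\psi$ be as in (ii). Recall that $\|x\psi-\psi x\|\le\psi(x^*x)^{1/2}+\psi(xx^*)^{1/2}$. If $\gamma$ is small enough, the second family shows that $\psi$ commutes with $w\otimes w$, for $w=w_\mu$, up to $C|F|\eta'$. To the same accuracy, for $\|x\|\le1$,
$$\psi(xw\otimes1)\approx\psi\big((x\otimes w^*)(w\otimes w)\big)\approx\psi\big((w\otimes w)(x\otimes w^*)\big)\approx\psi(wx\otimes1).$$
By the first family, the state $\psi_1=\psi(\,\cdot\otimes1)$ therefore commutes with each $u_s$ up to $C\eta$. Apply the Powers--St\o rmer inequality to the square root of its density. Since $\G$ is i.c.c.\ with property (T), we get $\|\psi_1-\tau\|\le C\eta^{1/2}$. The same holds in the second factor.

Consequently $x=w_\mu\otimes w_\mu-v_\mu\otimes v_\mu$ satisfies $\psi(x^*x+xx^*)\le C\eta^{1/2}$. So $\psi$ commutes with $v_\mu\otimes v_\mu$ up to $C\eta^{1/4}$, for $\mu\in F$. We may suppose that $F$ contains a Kazhdan set chosen independently of $\eta$. As $\Lambda$ is i.c.c., the same argument then gives $\|\psi-\tau\|\le C\eta^{1/8}$. \qed

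\section{Rapid decay of the comultiplication}

We use rectangular matrices over $M$. The trace $\tau$ and the norm $\|\cdot\|_2$ are extended to them without normalisation. A {\it column isometry} is a finite column $V$ over $M$ with $V^*V=1$. A matrix over $\CC G$ has {\it degree} at most $R$ if its entries are supported in the ball of radius $R$ of $G$.

\begin{definition}
An {\it approximation} of error $\eps$ and degree $R$ consists of a column isometry $V$, square matrices $a_s$ $(s\in P)$ and a row $B$. The $a_s$ and $B$ are contractions of degree at most $R$, and
$$\|a_s-V\theta(s)V^*\|_2\le\eps,\qquad\|BV-1\|_2\le\delta_0 .$$
Here $\delta_0>0$ is a small constant, fixed in the proof of Lemma \ref{corner}.
\end{definition}

We shall improve an approximation by averaging, somewhat as in \cite{kaz}: one side of a large triangle is replaced by the mean of the product of the other two. Fix an approximation with $\eps$ sufficiently small, and put
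$$r=\lceil\log^2\eps\rceil,\qquad n=r^{12},\qquad\eps'=\eps^{1+1/40},\qquad U_g=V\theta(g)V^*.$$
The notation $x\lesssim y$ means $x\le Cr^Cy$, with $C$ independent of the approximation. For $g=s_1\dots s_k\in S_k$ put $a_g=a_{s_1}\dots a_{s_k}$.

The $a_s$ might act on a corner of small trace as an unrelated representation of $\G$, and averaging would not remove such an error. We deal with this first.

\begin{lemma}\label{corner}
There are contractions $\tilde a_s$ of degree $\lesssim R$, with $\|\tilde a_s-U_s\|_2\lesssim\eps$, such that for every projection $f$
$$\EE_{g\in S_n}\|f\tilde a_gf\|_2^2\le C\tau(f)^{3/2}+\eps^3\tau(f).$$
\end{lemma}

\pf Let $K$ be an integer, large in terms of the constant $\gamma$ of Lemma \ref{test}. Put
$$Y=B^*y(BaB^*)B+K(1-B^*B),\qquad t=\tau(V^*YV).$$
Then $0\le Y\le C_0$ for a constant $C_0\ge1$, and $t\le1$ if $\delta_0$ and $\eps$ are small. By Lemmas \ref{decay} and \ref{irr}, the mean $\bar Y=\EE_{h\in S_r}a_h^*Ya_h$ satisfies $\|\bar Y-tVV^*\|_2\lesssim\eps$. Define
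$$Z=1-C_0^{-2}(\bar Y-t)^2,\qquad\tilde a_s=a_sZ.$$
These have the required degree and error.

Define positive elements $\Xi_j(x)$, for $x\in P$, by
$$\Xi_0(x)=f,\qquad\Xi_{j+1}(x)=q^{-2}\sum_{s\notin\lambda(x)}\tilde a_s\Xi_j(s)\tilde a_s^* .$$
Each has trace at most $\tau(f)$, and $\|\Xi_j\|=(\EE_x\|\Xi_j(x)\|_2^2)^{1/2}$ is nonincreasing in $j$. The mean to be estimated is $\EE_x\tau(f\Xi_n(x))\le\|f\|_2\|\Xi_n\|$. So it suffices to find a constant $C_1$ such that
$$\|\Xi_j\|\ge C_1\tau(f)\quad\Longrightarrow\quad\|\Xi_{j+2r}\|\le(1-r^{-10})\|\Xi_j\| .$$

Suppose that this fails for some $j$. Put $\xi_i=\EE_x\Xi_i(x)/\|\Xi_j\|$, and let $j<i<j+2r$. The spectral gap of the matrix $A$ in Lemma \ref{decay} shows that $\|\xi_i\|_2=1+O(r^{-5})$ and $\|\tilde a_s\xi_i\tilde a_s^*-\xi_{i+1}\|_2=O(r^{-5})$ for all $s$. Thus $Z$ and $a_sZ$ almost preserve the norm of $\xi_i$. Up to $O(r^{-2})$ in $L^2$, it follows that
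$$Z\xi_i\approx\xi_i,\qquad a_s^*a_s\xi_i\approx\xi_i,\qquad a_s\xi_ia_s^*\approx\xi_{i+1},\qquad a_s\xi_i\approx\xi_{i+1}a_s .$$
Hence $a_s\xi_i^2a_s^*\approx\xi_{i+1}^2$ and $a_s\xi_i^2\approx\xi_{i+1}^2a_s$ in $L^1$. For $j<i\le j+K$ we obtain
$$\tau(\xi_{i+r}^2Y)=\tau(\xi_i^2\bar Y)+O(1/r)=t+O(1/r).$$
Let $\varphi$ be the state whose density is proportional to $\sum_{j<i\le j+K}\xi_{i+r}^2$. Then $\varphi(Y)\le2$ and $\|a_s\varphi-\varphi a_s\|\le3/K$. In particular $\varphi(1-B^*B)\le2/K$. So the state $\psi$ on $M$ proportional to $\varphi(B^*\cdot B)$ commutes with $Ba_sB^*$ up to $O(K^{-1/2})$, and $\psi(y(BaB^*))\le3$. Lemma \ref{test} gives $\|\psi-\tau\|\le1/4$.

On the other hand $\tau(\xi_i)\le1/C_1$. So the spectral projection of $\xi_i$ for $(1,\infty)$ has trace at most $1/C_1$, and carries all but $1/C_1$ of $\tau(\xi_i^2)$. Therefore $\psi$ gives mass at least $1-2/C_1$ to a projection of trace at most $K/C_1$. This is a contradiction if $C_1$ is large. \qed

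\begin{lemma}\label{average}
For $g\in S_n$ let $A_g$ be the mean of $\tilde a_{g_2}\tilde a_{g_3}$ over the triangles $(g,g_2,g_3)$. There are columns $V_+(g)$ and $V_-(g)$, depending only on the last and the first $r$ letters of $g$ respectively, such that $\|V_\pm\|\le3$, $\|V_\pm-V\|_2\lesssim\eps$ and
$$\EE\|A_g-V_+(g)\theta(g)^*V_-(g)^*\|_2^2\lesssim\eps'^2 .$$
\end{lemma}

\pf Put $D_g=\tilde a_g-U_g$, so that $\|D_g\|\le2$ and $\|D_g\|_2\lesssim\eps$. Since $g_2g_3=g^{-1}$,
$$A_g=V\theta(g)^*V^*+Z_+\theta(g)^*V^*+V\theta(g)^*Z_-^*+\EE(D_{g_2}D_{g_3}\mid g),$$
where $Z_+=\EE(D_{g_2}V\theta(g_2)^*\mid g)$ and $Z_-=\EE(D_{g_3}^*V\theta(g_3)\mid g)$. By Lemma \ref{link}(ii), at a cost of $O(\eps^2)$ we may replace $Z_+$ and $Z_-$ by functions of the last and first $r$ letters of $g$ which obey the same bounds as $D_g$. Put $V_\pm=V+Z_\pm$. Applying Lemma \ref{decay} to the middle letters of $g$ gives $\EE\|Z_+\theta(g)^*Z_-^*\|_2^2\lesssim\eps^4$.

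It remains to bound the last term. With two triangles on $g$ as in Lemma \ref{link}, its mean square norm is
\begin{equation}\label{rhombus}
\EE\,\tau(D_{g_2}D_{g_3}D_{g_3'}^*D_{g_2'}^*).
\end{equation}
Let $f$ be the spectral projection of $\EE(D_g^*D_g+D_gD_g^*)$ for $(\eps^{1/2},\infty)$. Then $\tau(f)\lesssim\eps^{3/2}$. Lemma \ref{corner} for $\tilde a_g$, and Lemma \ref{decay} for $U_g$, give
\begin{equation}\label{both}
\EE\|fD_gf\|_2^2\lesssim\eps^{9/4}.
\end{equation}

Let $F(g)$ be either $(1-f)D_g^*D_g(1-f)$ or $(1-f)D_gD_g^*(1-f)$. Then $F\ge0$, $\EE F\le\eps^{1/2}$ and $\|F\|_2\lesssim\eps$. Choose $k$ with $q^k$ comparable to $\eps^{-1/5}$. The mean of $F$ given $k$ letters at one end is at most $Cq^{2k}\eps^{1/2}\le C\eps^{1/10}$. By Lemma \ref{link}(ii), the mean of $F$ given an adjacent side is therefore the sum of a term of operator norm at most $C\eps^{1/10}$ and a term of mean square $L^2$ norm $\lesssim\eps^{2+1/5}$. Pair this with $D_{g_3}D_{g_3}^*$, conditioning on $g_3$, or with $D_{g_2'}D_{g_2'}^*$, conditioning on $g$. The result is
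\begin{equation}\label{one}
\EE\|D_{g_2}(1-f)D_{g_3}\|_2^2+\EE\|D_{g_2'}^*(1-f)D_{g_2}\|_2^2\lesssim\eps^{2+1/10}.
\end{equation}
Substitute $D_{g_2}=fD_{g_2}f+fD_{g_2}(1-f)+(1-f)D_{g_2}$ in \eqref{rhombus}. By \eqref{both}, \eqref{one} and the Cauchy--Schwarz inequality, each of the three terms is $\lesssim\eps^{2+1/20}=\eps'^2$. \qed

\begin{proposition}\label{improve}
There are a column isometry $V'$ and contractions $a_s',B'$ of degree $\lesssim R$ such that $\|a_s'-V'\theta(s)V'^*\|_2\lesssim\eps'$ and $\|B'V'-V\|_2\lesssim\eps$.
\end{proposition}

\pf For column isometries write $X\sim Y$ if $XY^*$ is at $L^2$ distance $\lesssim\eps'$ from a contraction of degree $\lesssim R$. This relation is symmetric and transitive, and it is unchanged when both sides are multiplied on the right by $\theta(g)$.

To prove $X\sim Y$ it is enough to approximate $cXY^*$ for a scalar $c$ with $|c-1|\lesssim\eps$. For we can rotate $c$ to be positive and apply $a\mapsto(3a-aa^*a)/2$. This map preserves contractions, is $L^2$-Lipschitz on bounded sets, and replaces $c$ by $1+O((c-1)^2)$.

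Let $m=\lfloor n/2\rfloor$ and $m\le j\le m+4$. For $x,y\in P$ define columns
$$X_{x,j}=\big(q^{1-j}V_+(h')\theta(h')^*\big)_{h'},\qquad Y_{y,j}=\big(q^{1-n+j}V_-(h)\theta(h)\big)_h,$$
where $h'\in S_j$ begins with $x$ and $h\in S_{n-j}$ ends with $y$. By Lemma \ref{decay}, $X_{x,j}^*X_{x,j}$ and $Y_{y,j}^*Y_{y,j}$ are within $\eps^2$ in $L^2$ of the scalars $t_\pm^2=\EE\|V_\pm\|_2^2$, and $|t_\pm-1|\lesssim\eps$. Divide the columns by $t_\pm$. By polar decomposition, a further change of $O(\eps^2)$ makes them isometries, for which we keep the same names.

If $x\notin\lambda(y)$, then $(q^{2-n}A_{hh'})_{h',h}$ is a contraction, and by Lemma \ref{average} it approximates $t_+t_-X_{x,j}Y_{y,j}^*$. Thus $X_{x,j}\sim Y_{y,j}$. Any two points lie off a common line, so the $X_{x,j}$ with fixed $j$ are all related. Let $X_j$ be one of them. Up to $O(\eps^2)$, the column $X_{s,j+1}\theta(s)$ is obtained by stacking the columns $q^{-1}X_{x,j}$ with $x\notin\lambda(s)$. Therefore
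\begin{equation}\label{shift}
X_{j+1}\theta(s)\sim X_j\qquad(s\in P).
\end{equation}

Let $j=m$ or $m+1$. By \eqref{shift}, $X_{j+3}\theta(g)\sim X_j$ whenever $g$ is a product of three elements of $P$. One such product is $e$, and so $X_j\theta(g)\sim X_j$ for all of them. Multiplying $r$ approximants, we get for each $g\in S_{3r}$ a contraction $b_{j,g}$ of degree $\lesssim R$ with $\|b_{j,g}-X_j\theta(g)X_j^*\|_2\lesssim\eps'$.

The row $B_j=(q^{1-j}\tilde a_{h'})_{h'}$ is a contraction with $\|B_j-VX_j^*\|_2\lesssim\eps$. By Lemma \ref{decay},
$$\big\|\EE_g\,b_{m,g}B_m^*B_{m+1}b_{m+1,g}^*-cX_mX_{m+1}^*\big\|_2\lesssim\eps',$$
where $c=\tau(X_m^*B_m^*B_{m+1}X_{m+1})$ satisfies $|c-1|\lesssim\eps$. Hence $X_m\sim X_{m+1}$, and \eqref{shift} gives $X_m\theta(s)\sim X_m$. Take $V'=X_m$ and $B'=B_m$. \qed

\medskip
For a matrix $x$ over $M$, let $\|x\|_{(t)}$ be the $\ell^2$ norm of its Fourier coefficients on $G$, with weight $(1+|\cdot|)^t$. Call $x$ {\it smooth} if all these Sobolev norms are finite. The group $G$ has property (RD) \cite{rrs,jol1}. That is, $\|x\|\le C\|x\|_{(t_0)}$ for some $t_0$. It follows that $\|xy\|_{(t)}\le C\|x\|_{(t+t_0)}\|y\|_{(t)}$, and that the smooth matrices are stable under holomorphic functional calculus \cite{jol2}.

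\begin{theorem}\label{smooth}
There is a column isometry $V$ such that
$$\|V\theta(g)V^*\|_{(t)}\le C_t(1+|g|)^{t+1}\qquad(g\in\G,\ t\ge0).$$
\end{theorem}

\pf By Kaplansky's theorem there is an approximation with $V_0=B_0=1$ and error $\eps_0$ as small as we please. Iterate Proposition \ref{improve}, with $B_{i+1}=B_iB'$. This gives approximations with errors $\eps_{i+1}=\eps_i^{1+1/50}$ and degrees $R_i\le Ce^{Ci^2}$. Moreover $\|B_{i+1}V_{i+1}-B_iV_i\|_2\le\eps_i^{1/2}$. So the condition involving $\delta_0$ persists, and $B_iV_i$ converges in $L^2$ to a nonzero contraction $b\in M$.

The $i$-th approximation provides an element of degree at most $(|g|+4)R_i$ within $C(1+|g|)\eps_i^{1/2}$ of $b\theta(g)b^*$. Summing the successive differences gives
\begin{equation}\label{sob}
\|b\theta(g)b^*\|_{(t)}\le C_t(1+|g|)^{t+1}.
\end{equation}

Put $y_k=\EE_{g\in S_k}\theta(g)b^*b\theta(g)^*$, so that $\|y_k-\tau(b^*b)\|_2\le C\rho^k$. We claim that $y_k$ converges in norm. Let $z=y_{k+1}-y_k$. Expanding the outer factors of $z^3$ shows that $\|z\|^3\le4\max\|w\|$, where $w$ runs over the elements $b\theta(g)^*z\theta(h)b^*$ with $|g|,|h|\le k+1$. Now $\|w\|_2\le C\rho^k$, while $\|w\|_{(2t_0)}\le Ck^C$ by \eqref{sob}. Since $\|w\|^2\le C\|w\|_2\|w\|_{(2t_0)}$, the norm of $z$ is exponentially small. This proves the claim.

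Fix $k$ with $y_k$ invertible, and let $W=(|S_k|^{-1/2}b\theta(g)^*)_{g\in S_k}$. Then $W^*W=y_k$. The column isometry $V=Wy_k^{-1/2}$ equals $\phi(WW^*)W$, where $\phi$ is holomorphic near the spectrum of $WW^*$. The matrix $\phi(WW^*)$ is smooth, and the theorem follows from \eqref{sob} and the bound
$$\|xyz\|_{(t)}\le C\|x\|_{(t+t_0)}\|y\|_{(t)}\|z\|_{(t+t_0)}.\qquad\qed$$

\section{The image of a wall}

From now on $\theta(g)$ denotes $V\Delta(u_g)V^*$, with $V$ as in Theorem \ref{smooth}. It lies in a matrix algebra $\cM$ over $M$, and $p=\theta(e)$ is a projection of trace one. Write $\cM=W^*(\G)\bar\otimes N$, where $W^*(\G)$ is the first tensor factor of $M$. Then
$$H=L^2(\cM)=\ell^2(\G)\otimes L^2(N),\qquad x=\sum_{a\in\G}u_a\otimes x(a)\quad(x\in H).$$
The algebra $\cM$ acts on $H$ on the left, and functions on $\G$ act by multiplication. The {\it mass} of $x$ on a set $E\subset\G$ is $\|1_Ex\|_2^2$. Supports refer to the variable $a\in\G$, while degrees still refer to $G$. Let $\Tr$ be the trace on the basic construction $\langle\cM,e_N\rangle=\mathcal B(\ell^2(\G))\bar\otimes N$.

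\begin{lemma}\label{mix}
(i) The representation $\operatorname{Ad}\theta$ on $L^2(p\langle\cM,e_N\rangle p)$ has no nonzero $\G^0$-invariant vector.

(ii) If $\inf_g\hgt(u_g)=0$, then $\EE_{g\in S_n}\max_a\|\theta(g)(a)\|_2^2\le C\rho^n$.
\end{lemma}

\pf The coefficient of $\Delta(u_g)$ at $a$ has squared $L^2$ norm
$$K(g,a)=\sum_\mu|\tau(u_gv_\mu^*)|^2\,|\tau(u_av_\mu^*)|^2 .$$
Thus $\sum_gK(g,a)=1$ and $K(g,a)\le\hgt(u_g)^2$.

(i) Approximating $x,y\in\cM$ by elements of finite support shows that $\|E_N(x\theta(g)y)\|_2\to0$ as $g\to\infty$. So all coefficients of the representation vanish at infinity.

(ii) Let $Q\subset\cM\bar\otimes\cM$ be generated by $N\bar\otimes N$ and the elements $u_a\otimes u_a$. Choose $g_i$ with $\hgt(u_{g_i})\to0$. Then $\sum_aK(g_i,a)K(g_i,bac)\to0$ for all $b,c\in\G$. As in (i), it follows that $\|E_Q(x(\theta(g_i)\otimes\theta(g_i))y)\|_2\to0$ for all $x,y$. So the representation $\operatorname{Ad}(\theta\otimes\theta)$ on the basic construction for $Q$ tends weakly to zero along $g_i$, and has no nonzero $\G^0$-invariant vector. One of its coefficients is
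$$\|E_Q(\theta(g)\otimes\theta(g))\|_2^2=\sum_a\|\theta(g)(a)\|_2^4 .$$
Now apply Lemma \ref{decay}. \qed

\medskip
A quantity is {\it negligible} if it is $O(n^{-t})$ for every $t$. If $|g|\le Cn$, Theorem \ref{smooth} shows that truncating $\theta(g)$ to degree $n^2$ makes a negligible change in each Sobolev norm. By property (RD),
\begin{equation}\label{rd}
\|x\|\le n^C\|x\|_2\qquad\text{if $x$ has degree $O(n^2)$.}
\end{equation}

Let $\ell$ be $\ell_1$ or $\ell_2$. If $x\in\cM$ has finite support, then $x^{(z)}=e^{z\ell}xe^{-z\ell}$ is a bounded operator on $H$, entire in $z$, and $(xy)^{(z)}=x^{(z)}y^{(z)}$. If $x$ is supported where $\ell\le R$, then $e^{-zR}x^{(z)}$ is bounded on the right half plane, because $\ell$ is subadditive. The maximum principle gives
\begin{equation}\label{bern}
\|x^{(z)}\|\le e^{R\operatorname{Re}z}\|x\|\qquad(\operatorname{Re}z\ge0).
\end{equation}
The same applies to columns, and so to the norm $\|\EE\,x^*x\|^{1/2}$ of a random element $x$.

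\begin{proposition}\label{lln}
There are a sequence of integers $n\to\infty$ and numbers $\alpha,\beta\ge0$, not both zero, with the following property. Put $\kappa_i=\ell_i(\alpha,\beta)$. For each $c>0$ there is $r=o(n)$ such that, uniformly for $cn\le m\le n/c$ and for random $g\in S_m$,

(i) the mean mass of $\theta(g)$ on $\{\ell_i>\kappa_im+r\}$ is negligible, for $i=1,2$;

(ii) the mean mass of $\theta(g)$ on the elements of shape within $r$ of $m(\alpha,\beta)$ tends to $1$.
\end{proposition}

\pf Say that a pair $(\kappa_1,\kappa_2)$ is a {\it bound} along a sequence $n\to\infty$ if (i) holds for $m=n$ and some $r=o(n)$. In that case truncate $\theta(g)$ to degree $n^2$, restrict it to $\{\ell_i\le\kappa_in+r,\ i=1,2\}$, and divide by its norm if that exceeds $1$. The result is a contraction $\tth(g)$. By \eqref{rd}, $\theta(g)-\tth(g)$ is negligible in mean, in every Sobolev norm.

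Bounds exist. Indeed let $x_s$ be $\theta(s)$ truncated to degree $n^{1/2}$, and put $z=n^{-1/2}$. Smoothness gives $\|x_s^{(z)}\|\le1+Cz$. So $\|e^{z\ell}x_{s_1}\dots x_{s_k}\|_2\le Ce^{Cnz}$ for $k\le n$. Hence, for a larger $C$, every $\theta(g)$ with $g\in S_k$, $k\le n$, has negligible mass on $\{\ell>Cn\}$.

Cutting words into blocks of length $n$ shows that a bound along $n$ is a bound along $m$, whenever $m/n\to\infty$ and $m\le n^3$. By a diagonal argument there is a bound along some sequence for which $\kappa_1+\kappa_2$ is least possible, among all sequences. We claim that, along any sequence for which this pair is a bound, the mean mass on $\{\ell_i\le(\kappa_i-\eta)n\}$ tends to zero for every $\eta>0$.

Suppose not. We may assume that $\ell=\ell_1$ and that this mass is always at least $\eta$. Let $n'=n+\lfloor\sqrt n\rfloor$. For $gh\in S_{n'}$ with $g\in S_n$, put $x=\tth(g)\tth(h)$, where $\tth(h)$ is formed using the crude bound above. Write $x=x'+x''$, where $x'$ comes from the part of $\tth(g)$ on $\{\ell\le(\kappa_1-\eta)n\}$. Let $gh$ be random, subject to being followed by a prescribed letter. Averaging over $h$, by means of Lemma \ref{decay} and \eqref{rd}, gives
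$$\|\EE\,x'^*x'\|\le1+o(1),\qquad\|\EE\,x''^*x''\|\le1-\eta+o(1).$$
Take $z=t/n$, with $t$ a large constant. By \eqref{bern},
$$\|\EE\,x^{(z)*}x^{(z)}\|^{1/2}\le e^{t\kappa_1}\big(e^{-t\eta}+\sqrt{1-\eta}+o(1)\big)\le e^{t(\kappa_1-2\eta')}$$
for some $\eta'>0$. Cut a random word of length $nn'$ into $n$ blocks, and let $x_1,\dots,x_n$ be the corresponding elements. Averaging over the blocks from left to right gives
$$\EE\|e^{z\ell}x_1\dots x_n\|_2^2\le Ce^{2nt(\kappa_1-2\eta')}.$$
So $(\kappa_1-\eta',\kappa_2)$ is a bound along $nn'$. This contradicts minimality and proves the claim.

Replacing $n$ by $n^2$, we obtain (i) and (ii), with $\alpha=2\kappa_1-\kappa_2$ and $\beta=2\kappa_2-\kappa_1$. Finally, Lemmas \ref{mix}(i) and \ref{decay} give $\EE\|\theta(g)(a)\|_2^2\le C\rho^n$ for $g\in S_n$, uniformly in $a$. A ball of radius $o(n)$ therefore has mean mass $o(1)$, and so $(\alpha,\beta)\ne(0,0)$. \qed

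\medskip
We keep this sequence of integers $n$, and the notation $\tth(g)$ for $g\in S_m$.

\begin{proposition}\label{wall}
Either $\alpha=0$ or $\beta=0$.
\end{proposition}

\pf Suppose that $\delta=\min(\alpha,\beta)/20>0$. Choose $m$ at random between $n$ and $2n$, and then a random triangle $(g_1,g_2,g_3)$ of size $m$. Let
$$\chi(a)=\max\big(0,\ 1-|\sigma(a)-m(\alpha,\beta)|/\delta m\big),$$
and define $\chi'$ in the same way from $(\beta,\alpha)$. Define a contraction on $H$ by $T\xi=\chi'\cdot\big((\chi\xi)\tth(g_2)\big)$. Proposition \ref{lln} gives
\begin{equation}\label{total}
\EE\langle T\theta(g_1),\theta(g_3)^*\rangle\to1 .
\end{equation}
We shall split $T$ into two parts, each of which contributes nothing to this limit.

\smallskip
{\it Step 1: the splitting.} The operator $T$ commutes with $N$, and $\|[T,u_s]\|=O(1/n)$ for $s\in P\cup P^{-1}$. Regard $T$ as a matrix with entries $T(c,a)\in\mathcal B(L^2(N))$. If $T(c,a)\ne0$, Corollary \ref{geom}(ii) gives
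\begin{equation}\label{legs}
I(a,c)+J(a,c)\ge\min(\alpha,\beta)m-3\delta m=17\delta m .
\end{equation}
Let $f$ be $0$ below $\delta m$, $1$ above $2\delta m$, and linear in between. Put
$$T_1(c,a)=f(I(a,c))\,T(c,a),\qquad T_2=T-T_1 .$$
Multiplying entries by the indicator of $\{I\ge j\}$ is a compression to diagonal blocks. So multiplying them by a function of $I$ which vanishes at $0$ increases the norm by a factor no greater than its total variation. In particular $\|T_1\|\le1$.

By \eqref{legs} and Lemma \ref{base}, wherever $T(c,a)\ne0$ we have
$$f(I(sa,sc))=f(I(a,c)+j),\qquad j=\sigma_1(sa)-\sigma_1(a)\in\{-1,0,1\}.$$
Here $j$ depends only on $a$, and $f(\cdot+j)-f$ has total variation $O(1/n)$. Hence $\|[T_i,u_s]\|=O(1/n)$.

The entries of $T_1$ vanish unless $I\ge1$, and those of $T_2$ vanish unless $J\ge1$. By Lemma \ref{base}(i) and its dual, $T_i$ commutes with the function $a\mapsto\ell_i(sa)-\ell_i(a)$. Therefore, as $n\to\infty$, the operator $T_i$ commutes asymptotically in norm with each fixed $\theta(g)$, and with each fixed $x^{(z)}$ and its adjoint, formed with $\ell=\ell_i$. We treat $T_1$, with $\ell=\ell_1$.

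\smallskip
{\it Step 2: lengthening a word.} Fix $t>0$ and a term $k$ of our sequence. For $h\in S_k$, the element $\tth(h)$ is supported where $\ell\le R=\kappa_1k+o(k)$. By \eqref{bern},
$$A_h=e^{-tR/k}\,\tth(h)^{(t/k)}$$
is a contraction. We claim that, for random $hg\in S_{k+m}$,
\begin{equation}\label{raise}
\lim_{k\to\infty}\limsup_{n\to\infty}\EE\big(\|A_h\theta(g)-\theta(hg)\|_2^2+\|A_h^*\theta(hg)-\theta(g)\|_2^2\big)=0 .
\end{equation}
The mean here is at most $4\omega(t/k)$, where
$$\omega(z)=1-\operatorname{Re}\EE\langle e^{-zR}\tth(h)^{(z)}\theta(g),\theta(hg)\rangle .$$
This function is harmonic and nonnegative on the right half plane, so $\omega(z)/z$ is nonincreasing for real $z>0$.

Let $L(j)=\EE_{g\in S_j}\langle\ell\,\theta(g),\theta(g)\rangle$. Up to errors negligible in $k$, we have $\omega(0)=0$ and $\omega'(0)=R-\EE\big(L(m+k)-L(m)\big)$. The mean over $m$ telescopes, and by Proposition \ref{lln} it tends to $\kappa_1k$ as $n\to\infty$. Thus $\omega'(0)=o(k)$. Since $\tth(h)$ is supported in a ball of radius $O(k)$, \eqref{bern} and its analogue on the left half plane bound $\tth(h)^{(z)}$ for $|z|\le1/k$. So $\omega''=O(k^2)$ on $[0,k^{-3}]$. Hence $\omega(z)/z=o(k)$ at $z=k^{-3}$, and therefore at $z=t/k$. This proves \eqref{raise}. Shifting $m$ by a constant does not affect it.

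\smallskip
{\it Step 3: two triangles.} Let $(g_1',g_2',g_3)$ be a second triangle, independent of the first given $g_3$, with operator $T_1'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{two}
|\EE\langle T_1\theta(g_1),\theta(g_3)^*\rangle|^2\le\EE\langle T_1\theta(g_1),T_1'\theta(g_1')\rangle .
\end{equation}
To show that the right side tends to zero we may, by Lemma \ref{link}(i), condition on a fixed value $i$ of $I(g_1,g_1')$. Write $g_1=whg$ and $g_1'=wg'$, with $|w|=i$ and $|h|=k$.

Choose a random triangle $(h',h,h'')$ on $h$ such that $h'g'$ is reduced. The first letters of $h$ and $g'$ are distinct points, so this excludes only one of the $q+1$ possible last letters of $h'$. By Lemma \ref{link}(i), the laws of $hg$, $h'g'$ and $h''$ have bounded densities with respect to the uniform laws.

Step 1 allows us to cancel $\theta(w)$. Then \eqref{raise}, and Step 1 again, show that the inner product in \eqref{two} differs from
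$$\langle A_{h'}A_hT_1\theta(g),\,T_1'\theta(h'g')\rangle$$
by an error whose mean tends to zero when $n\to\infty$ and then $k\to\infty$. Now $\tth(h')\tth(h)-\tth(h'')^*$ has negligible mean norm and is supported where $\ell\le Ck$. Also $\tth(h'')^*$ is supported where $\ell\le\kappa_2k+o(k)$. So \eqref{bern} gives
$$\EE\|A_{h'}A_h\|\le e^{t(\kappa_2-2\kappa_1)}+o(1)=e^{-t\alpha}+o(1).$$
Since $t$ is arbitrary, \eqref{two} tends to zero. The same argument applies to $T_2$, with $\ell=\ell_2$ and $e^{-t\beta}$. This contradicts \eqref{total}. \qed

\section{Isomorphisms of group factors}

\begin{proposition}\label{height}
$\inf_g\hgt(u_g)>0$.
\end{proposition}

\pf Suppose not, so that Lemma \ref{mix}(ii) applies. By Proposition \ref{wall}, and duality in the variable $a$, we may assume that $\beta=0<\alpha$. Put $k=\lfloor\delta n\rfloor$ and $l=\lfloor\delta'k\rfloor$, where $\delta,\delta'>0$ are small constants. Let $r=o(n)$ serve in Proposition \ref{lln} for the lengths $n,k,n-k,l,k-l$. Write $E(s,t)$ for the set of elements of shape within $r$ of $(s,t)$.

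Put $j=\lfloor\alpha k-C_0r\rfloor$, with $C_0$ a large constant. For $x\in H$ and $A\in S_j$, let $x_A$ be the restriction of $x$ to $\{a:a[j]=A\}$. Let $(g_1,g_2,g_3)$ be a random triangle of size $n$, and put
$$x=1_{E(\alpha n,0)}\tth(g_1),\qquad\Pi=1_{E(0,\alpha n)}.$$
Then $\EE\|\Pi x\theta(g_2)\|_2^2\to1$. The plan is to show that this persists when $x$ is cut into the pieces $x_A$, although that is impossible if the Fourier coefficients of $\theta$ are small.

\smallskip
{\it Step 1: different pieces do not interfere.} We claim that
\begin{equation}\label{pieces}
\EE\sum_A\|\Pi x_A\theta(g_2)\|_2^2\to1 .
\end{equation}
Let $Q$ be the indicator of the ball of radius $\alpha n+2r$, and put
$$T=\sum_{A\ne A'}Qx_{A'}^*\Pi x_AQ\in\langle\cM,e_N\rangle .$$
The operator $\sum_Ax_A^*\Pi x_A$ is an average of operators $y^*\Pi y$ with $y=\sum\pm x_A$. So it has norm at most $n^C$, by \eqref{rd}. Also $(1-Q)\theta(g_2)$ is negligible in mean. It therefore suffices to show that the mean of
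$$\langle T\theta(g_2),\theta(g_2)\rangle=\Tr\big(T\,\theta(g_2)e_N\theta(g_2)^*\big)$$
tends to zero.

The entry $T(b',b)$ is a sum of terms $x(a')^*x(a)$ with $ab=a'b'=c$ and $a[j]\ne a'[j]$. By \eqref{tree}, $d(a,a')\ge2\alpha n-2j-Cr$, whereas $e$ and $c$ are both within $\alpha n+Cr$ of each of $a,a'$. By Corollary \ref{geom}(i), a pair $(a,a')$ occurs for at most $K=n^CC^{j+r}$ values of $c$. Translating by $c^{-1}$ shows in the same way that an entry has at most $K$ terms. Since $\sum_ax(a)x(a)^*\le1$,
$$\Tr(T^*T)\le K^2\sum_{a,a'}\|x(a')^*x(a)\|_2^2\le K^2 .$$
Now $T$ depends only on $g_1$. Apply Lemma \ref{link}(ii) with $\lfloor n/2\rfloor$ letters, and Lemmas \ref{mix}(i) and \ref{decay} to the remaining letters. This gives
$$\EE\big\|\EE\big(\theta(g_2)e_N\theta(g_2)^*\mid g_1\big)\big\|_{2,\Tr}\le C\rho^n .$$
If $\delta$ is small then $K\rho^n\to0$, and \eqref{pieces} follows.

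\smallskip
{\it Step 2: passing to a corner of the triangle.} Write $g_1=h_1g$ and $g_3=g'h_3$, where $(h_1,h_2,h_3)$ is the corner triangle of size $k$. Then $gg_2=h_2g'^{-1}$. Put
$$y=1_{E(\alpha k,0)}\tth(h_1),\qquad\Pi_0=1_{E(\alpha n,0)}.$$
Then $\EE\|x-\Pi_0y\tth(g)\|_2^2\to0$. If $a$ and $b$ are in the supports of $y$ and $\tth(g)$, and $ab\in E(\alpha n,0)$, then $(ab)[j]=a[j]$ by Corollary \ref{geom}(i). Hence $(\Pi_0y\tth(g))_A=\Pi_0y_A\tth(g)$. The squared norms of these vectors have a sum whose mean tends to $1$, while $\sum_A\|y_A\tth(g)\|_2^2\le1$. So $\Pi_0$ may be omitted, and
$$\EE\sum_A\|x_A-y_A\theta(g)\|_2^2\to0 .$$
Thus \eqref{pieces} becomes $\EE\sum_A\|\Pi y_A\tth(h_2)\tth(g')^*\|_2^2\to1$. By Corollary \ref{geom}(iii), only the part of $y_A\tth(h_2)$ in a ball of radius $\alpha k+Cr$ contributes. If $Q'$ is the indicator of this ball, it follows that
\begin{equation}\label{small}
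\EE\sum_A\|Q'y_A\tth(h_2)\|_2^2\to1 .
\end{equation}

\smallskip
{\it Step 3: the mean in \eqref{small} is negligible.} Let
$$E_A=\{a\in E(\alpha k,0):a[j]=A\}.$$
This set has diameter $O(r)$. Let $B_A$ be the set of $b$ such that $Q'(ab)=1$ for some $a\in E_A$. Put $\mu(A)=\|y_A\|_2^2$, and let $\nu$ be the mass distribution of $\tth(h_2)$. By \eqref{rd}, the sum in \eqref{small} is at most $n^C\sum_A\mu(A)\nu(B_A)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{four}
\Big(\sum_A\mu(A)\nu(B_A)\Big)^2\le\sum_{A,A'}\mu(A)\mu(A')\,\nu(B_A\cap B_{A'}).
\end{equation}
Call $A$ and $A'$ {\it close} if $d(a^{-1},a'^{-1})\le2\alpha(k-l)$ for some $a\in E_A$, $a'\in E_{A'}$.

If $A,A'$ are not close, Corollary \ref{geom}(i) gives $|B_A\cap B_{A'}|\le n^CC^{\alpha l+r}$. By Lemma \ref{mix}(ii), such pairs contribute at most $n^CC^{\alpha l+r}\rho^k$ to the mean of \eqref{four}. This is negligible if $\delta'$ is small.

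Now fix $A'$, and let $W$ be the union of the $E_A$ with $A$ close to $A'$. If $a\in W$, then $d(a^{-1},c)\le2\alpha(k-l)$ for some $c=fa'^{-1}$ with $|f|\le Cr$ and $a'\in E_{A'}$. There are at most $C^r$ such elements $c$. Both $a^{-1}$ and $c$ have shape $(0,\alpha k)+O(r)$. So the dual of \eqref{tree} gives $J(a^{-1},c)\ge\alpha l-Cr$.

Write $h_1=h'h''$ with $|h''|=l$. Suppose that $a=a_1a_2\in W$, with $a_1,a_2$ in the supports of $\tth(h'),\tth(h'')$. Then $|a_2|=\alpha l+O(r)$, and $a_2^{-1}$ is within $O(r)$ of $[e,a^{-1}]$. Hence $a_2^{-1}$ is within $O(r)$ of $c\langle\lfloor\alpha l\rfloor\rangle$. This confines $a_2$ to a set $F$ of at most $C^r$ elements, depending only on $A'$. Therefore
$$\|1_Wy\|_2\le\|1_F\tth(h'')\|_2+\|\tth(h_1)-\tth(h')\tth(h'')\|_2 .$$
The first term is at most $C^r\max_a\|\theta(h'')(a)\|_2$. By Lemma \ref{mix}(ii), the maximum over $A'$ of $\|1_Wy\|_2^2$ has negligible mean. This maximum bounds the contribution of the close pairs to \eqref{four}.

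So the mean in \eqref{small} is negligible, which is a contradiction. \qed

\begin{theorem}\label{main}
Let $\G$ be an $\widetilde A_2$ group, $\Lambda$ any group, and $\Phi:W^*(\G)\to W^*(\Lambda)$ an isomorphism. Then there are a group isomorphism $\phi:\G\to\Lambda$, a character $\chi$ of $\G$ and a unitary $w\in W^*(\Lambda)$ such that
$$\Phi(u_g)=\chi(g)\,wv_{\phi(g)}w^*\qquad(g\in\G).$$
In particular $\G$ and $\Lambda$ are isomorphic.
\end{theorem}

\pf The trace on a finite factor is unique, so $\Phi$ preserves the traces. Identify the two algebras by means of $\Phi$, and combine Proposition \ref{height} with Theorem \ref{ipv}. \qed

\begin{corollary}\label{out}
$\operatorname{Out}(W^*(\G))\cong\operatorname{Hom}(\G,\mathbb T)\rtimes\operatorname{Out}(\G)$.
\end{corollary}

\pf The natural map from right to left is onto, by the theorem. Suppose that $wu_gw^*=\chi(g)u_{\phi(g)}$ for all $g$. The moduli of the Fourier coefficients of $w$ are invariant under $h\mapsto\phi(g)hg^{-1}$. So $\phi$ agrees with an inner automorphism on a subgroup of finite index, and hence everywhere, because $\G$ is i.c.c. If $\phi$ is the identity, the same invariance shows that $w$ is scalar and $\chi=1$. \qed

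\medskip
We return finally to the subalgebras studied in \cite{rs}. Let $\mathcal A$ be a doubly periodic apartment containing $e$. Its {\it period group} $\G_0\cong\ZZ^2$ consists of the elements of $\G$ which act on $\mathcal A$ by translation, and $W^*(\G_0)$ is a masa of $W^*(\G)$ \cite[Corollary 2.5]{rs}.

\begin{corollary}\label{masa}
Let $\G_0<\G$ and $\G_0'<\G'$ be period groups in two $\widetilde A_2$ groups. Some isomorphism $W^*(\G)\to W^*(\G')$ carries $W^*(\G_0)$ onto $W^*(\G_0')$ if and only if some isomorphism $\G\to\G'$ carries $\G_0$ onto $\G_0'$.
\end{corollary}

\pf A period group is the centraliser of each of its subgroups of finite index. For an element of the centraliser moves the apartment a bounded distance, and so preserves it and acts on it by translation. (Compare \cite[Lemma 2.4]{rs}.)

Suppose that the two inclusions of algebras are isomorphic. By Theorem \ref{main} we may identify $\G$ with $\G'$ and assume that $w^*W^*(\G_0)w=W^*(\G_0')$ for a unitary $w$. The $\ell^2$ norm of $w$ on a coset $g\G_0'$ is then unchanged when $g$ is multiplied on the left by $\G_0$, as in \cite[Lemma 2.7]{rs}. So $\G_0$ has a finite orbit on $\G/\G_0'$. That is, for some $g$ the subgroup $\G_0\cap g\G_0'g^{-1}$ has finite index in $\G_0$. Being of rank two, it also has finite index in $g\G_0'g^{-1}$. Taking centralisers gives $\G_0=g\G_0'g^{-1}$. The converse is clear. \qed

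\begin{remark}
It was asked in \cite[\S2]{rs} whether these masas are ultrasingular. They never are, because a nontrivial character of $\G/\G^0$ gives an outer automorphism which preserves all of them. The proof above shows that only such obvious automorphisms occur. An automorphism preserving $W^*(\G_0)$ is composed of a character, an automorphism of $\G$ preserving $\G_0$, and conjugation by a unitary normalising $W^*(\G_0)$. For the singular masas of \cite[Theorem 2.8]{rs}, this unitary lies in $W^*(\G_0)$.
\end{remark}

\begin{remark}
For lattices in characteristic zero, \cite{oa1,oa2} also treat amplifications, twisted group factors and bimodules of finite index. We have not considered these here.
\end{remark}

\end{document}
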